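\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cE}{\mathcal E}

\title{\bf Mean-field percolation above six dimensions\\ without a spread-out parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that nearest-neighbour Bernoulli bond percolation on the body-centred cubic lattice satisfies the infrared bound and the triangle condition in every dimension $d\geq7$, so that $\gamma=\beta=1$ and $\delta=2$. This is the conjectured optimal range of dimensions. Handa, Kamijima, and Sakai had proved the result for $d\geq 9$. More generally, we treat every finite- or long-range model on $\Z^d$ whose kernel is invariant under coordinate reflections and whose edges change at least seven coordinates. No assumption is made on the range, the anisotropy, or the rate of decay of the kernel.

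The proof uses a lace expansion in which pivotal edges and double connections play no part, and whose $N$th coefficient is bounded by a single ladder diagram. All the numerical estimates can be checked by hand.
\end{abstract}

\section{Introduction}

A \textbf{kernel} on $\Z^d$ is a summable function $J:\Z^d\to[0,\infty)$, not identically zero, with $J(0)=0$ and $J(-x)=J(x)$. Given $\beta\geq0$, we declare each pair $\{x,y\}$ to be an open edge independently with probability
\[
P_\beta(y-x)=1-e^{-\beta J(y-x)}.
\]
Let $\bP_\beta$ be the law of this random graph, let $K_0$ be the cluster of the origin, and let $\beta_c$ be the supremum of the $\beta$ for which $K_0$ is almost surely finite. The \textbf{two-point function} is $\tau_\beta(x)=\bP_\beta(0\leftrightarrow x)$ and the \textbf{susceptibility} is $\chi_\beta=\sum_x\tau_\beta(x)$.

Above six dimensions the phase transition is expected to have the same exponents as a branching process, whatever the details of the kernel. By the work of Aizenman and Newman \cite{AN} and Barsky and Aizenman \cite{BA}, this follows from the \textbf{triangle condition}
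\[
\nabla_{\beta_c}:=\tau_{\beta_c}*\tau_{\beta_c}*\tau_{\beta_c}(0)<\infty .
\]
Hara and Slade \cite{HS} verified this condition for the hypercubic lattice when $d$ is large, and for every $d\geq7$ when the kernel is \emph{sufficiently spread out}. Their results were extended to spread-out long-range models in \cite{HHS}; see \cite{DMPS} for a different approach to spread-out models.

Less is known for a kernel that is fixed in advance. Fitzner and van der Hofstad \cite{FH} gave a computer-assisted proof for the hypercubic lattice with $d\geq11$. Handa, Kamijima, and Sakai \cite{HKS} observed that the random walk estimates are more favourable on the \textbf{body-centred cubic (BCC) lattice}, in which the neighbours of the origin are the points of $\{-1,1\}^d$, and reached $d\geq9$ there. Blanc-Renaudie \cite{BR} has recently shown that mean-field behaviour, when it holds, can be certified by a finite computation, without carrying this computation out. For kernels decaying like $\|x\|^{-d-\alpha}$, the non-perturbative programme that Hutchcroft began in \cite{H21} yields the mean-field volume tail when $\alpha<d/3$ \cite{H25}.

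In this paper we reach $d=7$ for the BCC lattice and for a large class of finite- and long-range models containing it. Call a kernel \textbf{oblique} if it is unchanged when the sign of any one coordinate is reversed, and every $x$ with $J(x)>0$ has at least seven non-zero coordinates. We write $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$ and
\[
\cE_\beta(k)=\sum_{x}\bigl(1-\cos(k\cdot x)\bigr)P_\beta(x).
\]

\begin{theorem}\label{thm:main}
Let $d\geq7$ and let $J$ be an oblique kernel on $\Z^d$. Then $0<\beta_c<\infty$ and
\begin{equation}\label{eq:IR}
\frac1{\chi_\beta^{-1}+1.18\,\cE_\beta(k)}\leq\hat\tau_\beta(k)\leq\frac1{\chi_\beta^{-1}+0.91\,\cE_\beta(k)}
\end{equation}
for every $0\leq\beta<\beta_c$ and $k\in[-\pi,\pi]^d$. Moreover, $\nabla_{\beta_c}\leq1.178$ and $1\leq\sum_xP_{\beta_c}(x)\leq1.031$. In particular,
\begin{equation}\label{eq:exponents}
\chi_{\beta_c-\varepsilon}\asymp\varepsilon^{-1},\qquad
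\bP_{\beta_c+\varepsilon}(|K_0|=\infty)\asymp\varepsilon,\qquad
\bP_{\beta_c}(|K_0|\geq n)\asymp n^{-1/2}
\end{equation}
as $\varepsilon\downarrow0$ and $n\to\infty$.
\end{theorem}

Here $\asymp$ means that the ratio of the two sides is bounded above and below by positive constants. Taking $J$ to be the indicator of $\{-1,1\}^d$ gives the following.

\begin{corollary}\label{cor:BCC}
For every $d\geq7$, nearest-neighbour bond percolation on the $d$-dimensional BCC lattice satisfies the triangle condition, has critical exponents $\gamma=\beta=1$ and $\delta=2$, and has $1\leq2^dp_c\leq1.031$.
\end{corollary}

We are not aware of an earlier proof of mean-field behaviour for nearest-neighbour bond percolation on a seven-dimensional Euclidean lattice. The triangle condition is not expected to hold on any lattice of dimension $d\leq6$.

\medskip
\noindent\textbf{Other kernels.} Obliqueness is used only to bound four random walk quantities. Let $D_\beta=P_\beta/\sum_xP_\beta(x)$, and let $\int$ denote integration against the uniform probability measure on $[-\pi,\pi]^d$.

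\begin{theorem}\label{thm:general}
Let $J$ be a kernel on $\Z^d$. Suppose that for every $0<\beta<\beta_c$ the step distribution $D=D_\beta$ satisfies
\begin{equation}\label{eq:RW}
\|D\|_\infty\leq\frac1{128},\quad
\int\frac{\hat D^2}{1-\hat D}\leq0.0095,\quad
\int\frac{\hat D^2}{(1-\hat D)^2}\leq0.016,\quad
\int\frac{|\hat D|^3}{(1-\hat D)^3}\leq0.044 .
\end{equation}
Then all the conclusions of Theorem~\ref{thm:main} hold.
\end{theorem}

Criteria of this kind, with constants that are not made explicit, appear in \cite{BCHSS,HHS}.

\begin{remark}
Our results do not settle the conjecture that \emph{every} kernel has mean-field behaviour above six dimensions. In particular, they do not apply to the hypercubic lattice with $7\leq d\leq10$, for which \eqref{eq:RW} fails by a wide margin.
\end{remark}

\subsection{About the proof}

The lace expansion was introduced by Brydges and Spencer \cite{BS} and adapted to percolation in \cite{HS}. The Hara--Slade expansion cuts a connection at its pivotal edges and repeatedly rewrites the probability of a connection \emph{avoiding} a set $A$ as the unrestricted probability minus a correction. As emphasized by Blanc-Renaudie and Hutchcroft \cite{BRH}, this amounts to solving a linear equation by a geometric series. The doubly connected pieces between pivotal edges produce a number of diagrams that grows exponentially with the order of the expansion.

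We keep the geometric series and change the equation. To describe the correction, we explore the cluster until it is stopped by $A$ and then restart from the points of $A$ that it has hit. The two-point function reappears immediately, with no need to wait for a pivotal edge. The tree-graph argument of \cite{AN} then bounds each coefficient by one ladder diagram. This is done in Section~\ref{sec:expansion}.

An infrared bound also requires estimates on these ladders weighted by $1-\cos(k\cdot x)$, as in \cite{BCHSS}. Such estimates usually need a bootstrapping hypothesis of their own, on the second differences of $\hat\tau$. In Section~\ref{sec:displacement} we avoid this with an identity that bounds weighted bubbles by \emph{unweighted} triangles, in the spirit of the Stroock--Varopoulos inequality. We also use a reflection symmetry of the ladder to halve the usual cost of distributing the weight along it.

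In Section~\ref{sec:proof} we combine these estimates to show that the single hypothesis $\cE_\beta\hat\tau_\beta\leq1.1$ improves itself. The theorems then follow by a continuity argument, a strategy that goes back to Slade \cite{Slade}.

Apart from the BK inequality \cite{BK}, we use the following three known facts. The last two are applied to the subgroup generated by the support of $J$, which is a connected, transitive, unimodular weighted graph.
\begin{enumerate}
\item If $\chi_\beta<\infty$ then $\hat\tau_\beta\geq0$ \cite{AN}.
\item If $\beta<\beta_c$ then $\chi_\beta<\infty$ \cite{AB,DT}.
\item If $\beta_c<\infty$ and $\nabla_{\beta_c}<\infty$ then \eqref{eq:exponents} holds \cite{AN,BA}; see \cite{H22} for weighted graphs.
\end{enumerate}

\subsection{Comparison to physics predictions}

For kernels decaying like $\|x\|^{-d-\alpha}$ with $d>6$, the predictions originating in the work of Sak \cite{Sak}, and reviewed in \cite[Section 1.3]{H21}, are that $\delta=2$ and $2-\eta=\min\{\alpha,2\}$ for every $\alpha>0$.

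Consider the oblique kernel $J(x)=\|x\|_2^{-d-\alpha}\mathbf 1(x_1x_2\cdots x_d\neq0)$, whose support generates $\Z^d$. For $\beta_c/2\leq\beta\leq\beta_c$, the function $\cE_\beta(k)$ is of order $\|k\|^{\min\{\alpha,2\}}$ when $\alpha\neq2$, with an extra logarithmic factor when $\alpha=2$. Theorem~\ref{thm:main} therefore gives $\delta=2$ for every $d\geq 7$ and $\alpha>0$, and gives
\[
\hat\tau_\beta(k)\asymp\frac1{\beta_c-\beta+\|k\|^{\min\{\alpha,2\}}}\qquad(\alpha\neq2,\ \beta_c/2\leq\beta<\beta_c).
\]
For this family both predictions thus hold on either side of the crossover, with $\eta$ defined in Fourier space.

\section{A first-hitting expansion}\label{sec:expansion}

In this section and the next we fix a kernel $J$ and $0<\beta<\beta_c$, and drop $\beta$ from the notation. We write $\delta$ for the indicator of the origin and $\langle f,g\rangle=\sum_xf(x)g(x)$, and set
\[
\sigma=\tau-\delta,\qquad L=P*\tau,\qquad B=\tau*\tau .
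\]
Summing over the first edge of an open path shows that $\sigma\leq L$. Define even, non-negative functions $f_n$ and $g_n$ by
\begin{equation}\label{eq:fg}
f_0=P,\qquad g_0=\delta,\qquad f_{n+1}=\sigma\cdot(B*f_n),\qquad g_{n+1}=\sigma\cdot(B*g_n).
\end{equation}

For $N\geq1$, a \textbf{ladder} of length $N$ ending at $x$ is a sequence of pairs $(a_i,a_i')_{i=0}^N$ of points of $\Z^d$ with $\sum_ia_i=\sum_ia_i'=x$. Its \textbf{rungs} are $y_i=\sum_{j\leq i}(a_j'-a_j)$, so that $y_N=0$, and its \textbf{weight} is
\begin{equation}\label{eq:weight}
\frac{\delta(a_0)P(a_0')+P(a_0)\delta(a_0')}2\ \prod_{i=1}^N\tau(a_i)\tau(a_i')\ \prod_{i=1}^{N-1}\sigma(y_i).
\end{equation}
Let $\Lambda_N(x)$ be the total weight of all such ladders. The two terms in the first factor contribute equally to $\Lambda_N(x)$, as one sees by exchanging the primed and unprimed variables.

\begin{prop}\label{prop:expansion}
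There exist summable functions $\pi_0,\pi_1,\ldots:\Z^d\to[0,\infty)$ with the following properties.
\begin{enumerate}
\item For every $N\geq1$ we have $\bigl\|\tau-\delta-\sum_{n=0}^{N-1}(-1)^n\pi_n*\tau\bigr\|_\infty\leq\|\pi_N\|_1$.
\item We have $\pi_0\leq P$. The function $\rho_1=P-\pi_0+\pi_1$ satisfies $\rho_1(0)\leq L(0)$ and $\rho_1(x)\leq\frac12L(x)^2$ for $x\neq0$.
\item For every $N\geq1$ we have $\pi_N\leq\Lambda_N$ and $\|\pi_N\|_1\leq\|f_{N-1}\|_1\|\sigma*\tau\|_\infty$.
\end{enumerate}
\end{prop}

We first describe the exploration behind the proposition. The cluster of $v$ \textbf{off} a set $A$ is its cluster once the vertices of $A$ have been deleted. We write $\tau^A(v,x)$ for the probability that this cluster contains $x$. A \textbf{state} is a pair $(A,v)$ with $A$ finite and $v\notin A$.

Suppose we are given a percolation configuration and disjoint finite sets $K$ and $W$. Order $W$ using independent uniform labels attached to the vertices. For each $w\in W$, let $A_w$ be the union of $K$ with the clusters off $K$ of the elements of $W$ that precede $w$. We call $w$ a \textbf{root} if $w\notin A_w$. The clusters off $K$ of the roots partition the set of vertices connected to $W$ off $K$.

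We will apply this construction to random sets $(K,W)$ such that each event $\{K=S,\,W=S'\}$ depends only on the edges touching $S$. In this case the event that $w$ is a root with $A_w=A'$ depends only on the labels and the edges touching $A'$. On this event the cluster of $w$ off $K$ coincides with its cluster off $A'$, which depends only on the remaining edges. It follows that
\begin{equation}\label{eq:roots}
\bP(x\text{ is connected to $W$ off }K)=\bE\sum_{w\text{ a root}}\tau^{A_w}(w,x).
\end{equation}

\begin{lemma}\label{lem:hit}
Let $(A,v)$ be a state, let $K$ be the cluster of $v$ off $A$, and let $W$ be the set of vertices of $A$ joined to $K$ by an open edge. Then
\begin{equation}\label{eq:hit}
\tau^A(v,x)=\tau(x-v)-\bE\sum_{w\text{ a root}}\tau^{A_w}(w,x)
\end{equation}
for every $x$. Moreover, for all vertices $w$ and $z$,
\begin{align}
\bP(w\text{ is a root})&\leq\mathbf 1(w\in A)\,\sigma(w-v),\label{eq:hit1}\\
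\bP(w\text{ is a root},\ z\in A_w)&\leq\mathbf 1(w\in A)\sum_c\tau(c-v)\sigma(w-c)\tau(z-c).\label{eq:hit2}
\end{align}
\end{lemma}

\begin{proof}
The cluster of $v$ is the disjoint union of $K$ and the set of vertices connected to $W$ off $K$, so \eqref{eq:hit} follows from \eqref{eq:roots}. A root belongs to $A$, is therefore different from $v$, and is connected to $v$. This gives \eqref{eq:hit1}.

Now suppose that $w$ is a root and that $z\in A_w$. The open edges inside $A_w$ form a connected graph containing $v$, and $w\notin A_w$ is joined to this graph by an open edge. Choose a simple open path from $v$ to $z$ inside $A_w$. Follow an open path from $w$ until it first meets the chosen path, at a vertex $c$ say. Then $c\neq w$, and the connections $v\leftrightarrow c$, $c\leftrightarrow w$, and $c\leftrightarrow z$ occur disjointly. The BK inequality gives \eqref{eq:hit2}.
\end{proof}

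\begin{proof}[Proof of Proposition~\ref{prop:expansion}]
Begin by taking $K=\{0\}$ and letting $W$ be the set of open neighbours of the origin. For each state $(A,w)$, let $\mu_0(A,w)$ be the probability that $w$ is a root with $A_w=A$. By \eqref{eq:roots},
\[
\tau(x)=\delta(x)+\sum_{(A,v)}\mu_0(A,v)\tau^A(v,x).
\]
Let $Q((A,v),(A',w))$ be the probability that $w$ is a root with $A_w=A'$ in the setting of Lemma~\ref{lem:hit}. Define
\[
\mu_n=\mu_0Q^n,\qquad\pi_n(v)=\sum_A\mu_n(A,v),\qquad M_n(v,z)=\sum_{A\ni z}\mu_n(A,v).
\]
The bounds \eqref{eq:hit1} and \eqref{eq:hit2} become
\begin{align}
\pi_{n+1}(w)&\leq\sum_vM_n(v,w)\sigma(w-v),\label{eq:rec1}\\
M_{n+1}(w,z)&\leq\sum_{v,c}M_n(v,w)\tau(c-v)\sigma(w-c)\tau(z-c).\label{eq:rec2}
\end{align}

We first prove the second claim. A root in the initial step is an open neighbour of $0$, so $\pi_0\leq P$. Fix $w,z\neq0$. If $w\in W$ and $z\in A_w$, then there exists $w'\neq w$ such that the edges $\{0,w\}$ and $\{0,w'\}$ are open, $w'$ precedes $w$, and $w'$ is connected to $z$ off $\{0\}$. These four conditions are independent, so
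\[
\bP(w\in W,\ z\in A_w)\leq\frac12P(w)\sum_{w'}P(w')\tau(z-w')=\frac12P(w)L(z).
\]
This bounds $M_0(w,z)$, and when $z=w$ it also bounds $P(w)-\pi_0(w)$. By \eqref{eq:rec1}, every $x\neq0$ therefore satisfies
\[
\rho_1(x)\leq\frac12L(x)\bigl(P(x)+P*\sigma(x)\bigr)=\frac12L(x)^2 .
\]
Since $M_0(w,0)\leq P(w)$, we also have $\rho_1(0)=\pi_1(0)\leq P*\sigma(0)=L(0)$.

We next prove the third claim. If $w$ is a root in the initial step and $z\in A_w$, then $0$ is connected to $z$ without using the edge $\{0,w\}$. Hence $M_0(w,z)\leq P(w)\tau(z)$. Define
\[
H_0(c,v)=\delta(c)P(v),\qquad H_{n+1}(c',v')=\sigma(v'-c')\sum_{c,v}H_n(c,v)\tau(v'-c)\tau(c'-v).
\]
Induction using \eqref{eq:rec2} gives $M_n(v,z)\leq\sum_cH_n(c,v)\tau(z-c)$, and so
\begin{equation}\label{eq:piH}
\pi_N(x)\leq\sum_{c,v}H_{N-1}(c,v)\tau(x-c)\sigma(x-v).
\end{equation}
Each step in the recursion for $H_n$ extends two paths by one factor of $\tau$ each and joins their new endpoints by a factor of $\sigma$. Replacing the last $\sigma$ in \eqref{eq:piH} by $\tau$ thus turns its right-hand side into $\Lambda_N(x)$. Another induction gives $\sum_cH_n(c,c+y)=f_n(y)$, and summing \eqref{eq:piH} over $x$ yields the bound on $\|\pi_N\|_1$. This bound is finite because $\chi<\infty$.

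Finally, applying \eqref{eq:hit} $N$ times gives
\[
\tau(x)=\delta(x)+\sum_{n=0}^{N-1}(-1)^n\pi_n*\tau(x)+(-1)^N\sum_{(A,v)}\mu_N(A,v)\tau^A(v,x),
\]
which implies the first claim.
\end{proof}

If $\sum_N\|\pi_N\|_1<\infty$, the proposition yields the exact equation
\begin{equation}\label{eq:OZ}
\tau=\delta+\Pi*\tau,\qquad\text{where}\qquad\Pi=\sum_{N\geq0}(-1)^N\pi_N .
\end{equation}
In this case $(1-\hat\Pi)\hat\tau=1$, so that $\hat\tau$ is strictly positive and $\Pi$ is even.

\section{Displacement estimates}\label{sec:displacement}

Fix $k\in[-\pi,\pi]^d$ and write $\varphi(x)=1-\cos(k\cdot x)$. We estimate $\langle\varphi,\Lambda_N\rangle$ in terms of the \textbf{weighted bubble}
\[
U(z)=\sum_a\varphi(a)\tau(a)\tau(z-a).
\]
The first lemma controls $U$ without any hypothesis on the regularity of $\hat\tau$.

\begin{lemma}\label{lem:bubble}
Suppose that $\sum_N\|\pi_N\|_1<\infty$ and let $S=(\varphi\Pi)*\tau*\tau*\tau$. Then
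\[
U(0)\leq\frac13S(0)\qquad\text{and}\qquad U(z)\leq S(z)+S(0)\quad\text{for every }z\in\Z^d .
\]
\end{lemma}

\begin{proof}
Write $q=\hat\tau(\ell)$ and $q_\pm=\hat\tau(\ell\pm k)$. Since $\hat\Pi=1-1/\hat\tau$, we have
\[
\hat U(\ell)=\frac q2\sum_\pm(q-q_\pm)\qquad\text{and}\qquad\hat S(\ell)=\frac{q^3}2\sum_\pm\Bigl(\frac1{q_\pm}-\frac1q\Bigr).
\]
Subtracting gives
\[
\hat S(\ell)-\hat U(\ell)=\frac12\sum_\pm\frac q{q_\pm}(q-q_\pm)^2\geq0 .
\]
A function with non-negative Fourier transform is bounded in absolute value by its value at the origin. Hence $U(z)-S(z)\leq S(0)-U(0)\leq S(0)$, which is the second claim.

For the first claim, integrate over $\ell$ and translate by $k$ in the term containing $q_-$. This gives
\[
S(0)-U(0)=\frac12\int\Bigl(\frac q{q_+}+\frac{q_+}q\Bigr)(q-q_+)^2\geq\int(q-q_+)^2=2U(0),
\]
where the last equality is Parseval's identity.
\end{proof}

The usual way to distribute a weight along a diagram is the inequality
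\begin{equation}\label{eq:cos}
1-\cos(\theta_1+\cdots+\theta_n)\leq n\sum_{j=1}^n(1-\cos\theta_j),
\end{equation}
which follows from Cauchy--Schwarz and the subadditivity of $\theta\mapsto\sqrt{1-\cos\theta}$. For ladders we can save a factor of two by using the following variant.

\begin{lemma}\label{lem:product}
Let $n\geq2$ and let $z_1,\ldots,z_n$ be points of the closed unit disc whose product is real. Then
\[
1-\prod_{j=1}^nz_j\leq\frac n2\sum_{j=1}^n(1-\operatorname{Re}z_j).
\]
\end{lemma}

\begin{proof}
If the product is non-negative, the left-hand side is $1-\prod_j|z_j|\leq\sum_j(1-|z_j|)$ and we are done. Otherwise write $z_j=r_je^{i\theta_j}$ with $|\theta_j|\leq\pi$, so that $\sum_j\theta_j\equiv\pi$ modulo $2\pi$. We claim that
\begin{equation}\label{eq:angles}
\sum_j(1-\cos\theta_j)\geq\frac4n .
\end{equation}
If $|\theta_j|\leq\pi/2$ for every $j$, this follows from $1-\cos\theta_j\geq4\theta_j^2/\pi^2$ and $\sum_j\theta_j^2\geq\pi^2/n$. If instead $\cos\theta_1\leq0$, say, we apply \eqref{eq:cos} to the other $n-1$ angles and obtain
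\[
\sum_j(1-\cos\theta_j)\geq1-\cos\theta_1+\frac{1+\cos\theta_1}{n-1}\geq\frac n{n-1}\geq\frac4n .
\]

It remains to show that $1+\prod_jr_j\leq\frac n2\sum_j(1-r_j\cos\theta_j)$. Both sides are affine in each $r_j$, so we may assume that every $r_j$ is $0$ or $1$. If all are $1$, this is \eqref{eq:angles}. If some $r_j$ is $0$, the left-hand side is $1$ and the right-hand side is at least $n/2$.
\end{proof}

\begin{lemma}\label{lem:ladder}
For every $N\geq1$,
\[
\langle\varphi,\Lambda_N\rangle\leq\frac{N+1}2\Bigl[\frac12\langle\varphi P,B*g_{N-1}\rangle+\sum_{i=1}^N\langle f_{i-1}*g_{N-i},U\rangle\Bigr].
\]
\end{lemma}

\begin{proof}
For each $0\leq i\leq N$, the substitution $(a_i,a_i')\mapsto(-a_i',-a_i)$ preserves every rung and the weight \eqref{eq:weight}. These substitutions are commuting involutions of the set of all ladders of length $N$. Averaging over the group that they generate replaces $e^{ik\cdot x}$, where $x=\sum_ja_j$, by
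\[
\prod_{j=0}^Nz_j,\qquad z_j=\frac{e^{ik\cdot a_j}+e^{-ik\cdot a_j'}}2=e^{ik\cdot(a_j-a_j')/2}\cos\frac{k\cdot(a_j+a_j')}2 .
\]
This product is real because $\sum_j(a_j-a_j')=0$. By Lemma~\ref{lem:product}, we may therefore bound $\langle\varphi,\Lambda_N\rangle$ by replacing $\varphi(x)$ with
\[
\frac{N+1}2\sum_{i=0}^N\frac{\varphi(a_i)+\varphi(a_i')}2 .
\]

Consider the term with index $i\geq1$, and fix the rungs $y_{i-1}$ and $y_i$. Summing over the earlier pairs gives $f_{i-1}(y_{i-1})$, summing over the later pairs gives $g_{N-i}(y_i)$, and summing over $(a_i,a_i')$ gives $U(y_i-y_{i-1})$. This term therefore contributes $\langle f_{i-1}*g_{N-i},U\rangle$. In the term with $i=0$, one of $a_0$ and $a_0'$ vanishes and the other is $\pm y_0$, so the contribution is $\frac12\langle\varphi P,B*g_{N-1}\rangle$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We now combine the estimates of the last two sections into a bootstrapping lemma.

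\begin{lemma}\label{lem:bootstrap}
Let $0<\beta<\beta_c$. Suppose that $D_\beta$ satisfies \eqref{eq:RW} and that
\begin{equation}\label{eq:hyp}
\cE_\beta(k)\hat\tau_\beta(k)\leq1.1\qquad\text{for every }k .
\end{equation}
Then $\sum_xP_\beta(x)\leq1.031$, $\tau_\beta*\tau_\beta*\tau_\beta(0)\leq1.178$, and
\begin{equation}\label{eq:improved}
0.913\,\cE_\beta(k)\leq\frac1{\hat\tau_\beta(k)}-\frac1{\chi_\beta}\leq1.175\,\cE_\beta(k)\qquad\text{for every }k .
\end{equation}
In particular, \eqref{eq:hyp} holds with $1.1$ replaced by $1.096$.
\end{lemma}

\begin{proof}
We drop $\beta$ from the notation and write $b=\sum_xP(x)$, so that $\cE=b(1-\hat D)$.

\medskip
\noindent\emph{Step 1: unweighted diagrams.} By \eqref{eq:hyp} and the positivity of $\hat\tau$,
\[
0\leq b\hat\tau\leq\frac{1.1}{1-\hat D}\qquad\text{and}\qquad|\hat L|\leq\frac{1.1|\hat D|}{1-\hat D}.
\]
We have $\int\hat\tau=1$, $\int\hat D=0$, and $(1-\hat D)^{-1}=1+\hat D+\hat D^2/(1-\hat D)$. Integrating the first inequality therefore gives $b\leq1.1\cdot1.0095\leq1.111$. Since $L=P+P*\sigma\leq P+P*L$, Fourier inversion and \eqref{eq:RW} give
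\begin{align*}
\|L\|_\infty&\leq1.111\,(1/128+1.1\cdot0.0095)\leq0.0203,\\
\|L*L\|_\infty&\leq1.1^2\cdot0.016\leq0.0194,\\
\|L*L*L\|_\infty&\leq1.1^3\cdot0.044\leq0.0586 .
\end{align*}
Set $t=0.118$. Expanding $\tau=\delta+\sigma$ and using $\sigma\leq L$, we obtain
\begin{equation}\label{eq:sup}
\|\sigma*\tau\|_\infty\leq0.0397,\quad\|B-\delta\|_\infty\leq0.06,\quad\|\sigma*B\|_\infty\leq t,\quad\|\tau*B-\delta\|_\infty\leq0.178,
\end{equation}
as well as $\|\tau\|_2^2=1+\sigma*\sigma(0)\leq1.0194$. The last inequality in \eqref{eq:sup} gives the claimed bound on the triangle.

\medskip
\noindent\emph{Step 2: convergence of the expansion.} For $h\geq0$ we have $\|\sigma\cdot(B*h)\|_1=\langle h,\sigma*B\rangle\leq t\|h\|_1$. Hence $\|f_n\|_1\leq bt^n$ and $\|g_n\|_1\leq t^n$. Proposition~\ref{prop:expansion} now gives $\|\pi_N\|_1\leq0.0397\,bt^{N-1}$ for $N\geq1$, so \eqref{eq:OZ} holds. Write
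\[
\Pi=P-\rho+\nu,\qquad\rho=\rho_1+\pi_3+\pi_5+\cdots,\qquad\nu=\pi_2+\pi_4+\cdots .
\]
Both $\rho$ and $\nu$ are non-negative. The terms $\pi_3,\pi_5,\ldots$ have total mass at most $0.0397\cdot1.111\,t^2/(1-t^2)\leq0.0007$. Together with the bounds on $\rho_1$, this gives
\begin{equation}\label{eq:mass}
\sum_{x\neq0}\rho(x)\leq\frac{0.0194}2+0.0007=0.0104\qquad\text{and}\qquad\|\rho\|_1\leq0.0203+0.0104\leq0.031 .
\end{equation}
Since $b-\|\rho\|_1\leq\hat\Pi(0)=1-1/\chi$, we deduce that $b\leq1.031$.

We will also need the estimates
\begin{equation}\label{eq:fgsup}
\|f_n\|_\infty\leq0.013\,t^n\quad(n\geq0)\qquad\text{and}\qquad\|g_n\|_\infty\leq0.013\,t^n\quad(n\geq1).
\end{equation}
The initial cases hold because $\|f_0\|_\infty\leq1.031/128$ and $\|g_1\|_\infty\leq0.0203\cdot0.06$, where we used that $\sigma(0)=0$. The induction step follows from
\[
\|\sigma\cdot(B*h)\|_\infty\leq0.0203\,(\|h\|_\infty+0.06\|h\|_1)
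\]
and $0.0203\,(0.013+0.06\cdot1.031)\leq0.013\,t$.

\medskip
\noindent\emph{Step 3: the weighted coefficients with $N\geq2$.} Fix $k$ and let $\varphi$, $U$, and $S$ be as in Section~\ref{sec:displacement}. Put
\[
\cE=\langle\varphi,P\rangle,\qquad\Phi=\varphi\cdot(P+\nu),\qquad X=\|\Phi\|_1,\qquad Y=\langle\varphi,\rho\rangle .
\]
The numbers $X$ and $Y$ are finite, and $\cE\leq X$. Since $\varphi\Pi\leq\Phi$, the bound \eqref{eq:sup} gives $S(z)\leq\Phi(z)+0.178X$. As $\Phi(0)=0$, Lemma~\ref{lem:bubble} yields
\begin{equation}\label{eq:Ubounds}
U(0)\leq\frac{0.178}3X\qquad\text{and}\qquad\langle h,U\rangle\leq\bigl(\|h\|_\infty+0.356\|h\|_1\bigr)X\quad\text{for }h\geq0 .
\end{equation}
Let $N\geq2$ and $1\leq i\leq N$. By \eqref{eq:fgsup} and \eqref{eq:Ubounds},
\begin{align*}
\langle f_{i-1}*g_{N-i},U\rangle&\leq(0.013+0.356\cdot1.031)\,t^{N-1}X\leq0.381\,t^{N-1}X,\\
\tfrac12\langle\varphi P,B*g_{N-1}\rangle&\leq\tfrac12(0.013+0.06)\,t^{N-1}\cE\leq0.019\,Nt^{N-1}X .
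\end{align*}
Lemma~\ref{lem:ladder} and the bound $\pi_N\leq\Lambda_N$ therefore give
\[
\langle\varphi,\pi_N\rangle\leq0.4\binom{N+1}2t^{N-1}X\qquad\text{for }N\geq2 .
\]
The sums of $\binom{N+1}2t^{N-1}$ over even $N\geq2$ and over odd $N\geq3$ are, respectively,
\[
\frac{(1-t)^{-3}-(1+t)^{-3}}2\leq0.371\qquad\text{and}\qquad\frac{(1-t)^{-3}+(1+t)^{-3}}2-1\leq0.0866 .
\]
The first of these shows that $X\leq\cE+0.1484X$. Since $X$ is finite, we conclude that
\begin{equation}\label{eq:X}
X\leq1.175\,\cE,\qquad U(0)\leq0.0698\,\cE,\qquad\sum_{N=3,5,\ldots}\langle\varphi,\pi_N\rangle\leq0.0408\,\cE .
\end{equation}

\medskip
\noindent\emph{Step 4: the leading correction.} By Proposition~\ref{prop:expansion}, $\langle\varphi,\rho_1\rangle\leq\frac12\|\sqrt\varphi\,L\|_2^2$. The equation \eqref{eq:OZ} gives $\sigma=\Pi*\tau\geq L-\rho*\tau$. Since $\sqrt\varphi$ is subadditive, it follows that
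\[
\sqrt\varphi\,L\leq\sqrt\varphi\,\tau+\rho*(\sqrt\varphi\,\tau)+(\sqrt\varphi\,\rho)*\tau .
\]
We have $\|\sqrt\varphi\,\tau\|_2^2=U(0)$, while Cauchy--Schwarz and \eqref{eq:mass} give $\|\sqrt\varphi\,\rho\|_1^2\leq0.0104\,Y$. Young's inequality then gives
\[
\|\sqrt\varphi\,L\|_2\leq1.031\sqrt{0.0698\,\cE}+\sqrt{1.0194\cdot0.0104\,Y}.
\]
Using $(r+s)^2\leq\frac{10}9r^2+10s^2$, we obtain $\langle\varphi,\rho_1\rangle\leq0.0413\,\cE+0.0531\,Y$. Adding the last bound of \eqref{eq:X} gives $Y\leq0.0821\,\cE+0.0531\,Y$, and hence $Y\leq0.087\,\cE$.

Finally, $1/\hat\tau(k)-1/\chi=\langle\varphi,\Pi\rangle$ lies between $\cE-Y$ and $X$. This proves \eqref{eq:improved}, and the last claim follows because $1/0.913<1.096$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Path counting shows that $\beta_c>0$. For $0\leq\beta<\beta_c$, let
\[
F(\beta)=\sup_k\cE_\beta(k)\hat\tau_\beta(k).
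\]
We first check that $F$ is continuous. Let $\beta<\beta'<\beta_c$, and realize $\bP_{\beta'}$ as the union of independent configurations with parameters $\beta$ and $\beta'-\beta$. Splitting an open path at its first edge outside the first configuration and applying the BK inequality gives
\[
0\leq\tau_{\beta'}-\tau_\beta\leq(\beta'-\beta)\,\tau_\beta*J*\tau_{\beta'} .
\]
Since $\chi_{\beta'}<\infty$, the map $\beta\mapsto\tau_\beta$ is continuous from $[0,\beta_c)$ to $\ell^1$. The same is true of $\beta\mapsto P_\beta$, so $F$ is continuous.

We have $F(0)=0$, and Lemma~\ref{lem:bootstrap} shows that $F$ takes no value in $(1.096,1.1]$. Thus \eqref{eq:hyp}, and with it every conclusion of the lemma, holds for all $0<\beta<\beta_c$. This proves \eqref{eq:IR}, the case $\beta=0$ being trivial.

By \eqref{eq:RW}, the support of $J$ has at least $128$ points. The bound $\sum_xP_\beta(x)\leq1.031$ therefore forces $\beta_c<\infty$, and this bound extends to $\beta_c$ by continuity. The inequality $\sum_xP_{\beta_c}(x)\geq1$ follows from path counting. Each $\tau_\beta(x)$ is increasing and left-continuous in $\beta$, so monotone convergence gives $\nabla_{\beta_c}\leq1.178$. The triangle condition implies \eqref{eq:exponents}.
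\end{proof}

It remains to verify \eqref{eq:RW} for oblique kernels. We do this by comparison with simple random walk on the seven-dimensional BCC lattice, whose return probabilities factorize over the coordinates as in \cite{HKS}.

\begin{lemma}\label{lem:RW}
Every oblique kernel $D$ with $\sum_xD(x)=1$ satisfies \eqref{eq:RW}.
\end{lemma}

\begin{proof}
Each point of the support has at least $2^7$ distinct images under sign changes, so $\|D\|_\infty\leq1/128$. Averaging over sign changes also gives
\[
\hat D(k)=\sum_xD(x)\prod_{j=1}^d\cos(k_jx_j).
\]
Suppose that $x$ has $m\geq7$ non-zero coordinates and that $k$ is uniform on $[-\pi,\pi]^d$. Then $Z=\prod_j\cos(k_jx_j)$ has a symmetric law, and
\[
\bE Z^{2n}=c_n^m\leq c_n^7,\qquad\text{where }c_n=4^{-n}\binom{2n}n .
\]

Write $s_-=\max\{-s,0\}$ and define, for $s\in[-1,1)$,
\[
\psi_1(s)=\frac{s^2}{1-s},\qquad\psi_2(s)=\frac{s^2}{(1-s)^2}+\frac{s^4}{24},\qquad\psi_3(s)=\frac{s^3}{(1-s)^3}+\frac8{27}s_-^2 .
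\]
These functions dominate the three integrands in \eqref{eq:RW}. For $\psi_3$ this uses $r/(1+r)^3\leq4/27$ for $r\geq0$. They are also convex:
\begin{itemize}
\item We have $\psi_1''(s)=2/(1-s)^3$.
\item The first term of $\psi_2$ has second derivative $(2+4s)/(1-s)^4$. This is non-negative for $s\geq-1/2$ and is at least $-1/8$ on $[-1,-1/2]$, where the second term contributes at least $1/8$.
\item The first term of $\psi_3$ has second derivative $6s(1+s)/(1-s)^5$. This is non-negative for $s\geq0$ and is at least $-6\cdot4^4/5^5>-16/27$ for $s<0$.
\end{itemize}
By Jensen's inequality, it suffices to bound $\bE\psi_j(Z)$. Expanding the even parts of the $\psi_j$ in power series, we obtain
\begin{align*}
\int\psi_1(\hat D)&\leq\sum_{n\geq1}c_n^7,\\
\int\psi_2(\hat D)&\leq\sum_{n\geq1}(2n-1)c_n^7+\frac{c_2^7}{24},\\
\int\psi_3(\hat D)&\leq\sum_{n\geq1}\binom{2n-1}2c_n^7+\frac4{27}c_1^7 .
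\end{align*}

The first four values of $c_n$ are $1/2$, $3/8$, $5/16$, and $35/128$, so that
\[
c_1^7\leq0.007813,\qquad c_2^7\leq0.001043,\qquad c_3^7\leq0.000292,\qquad c_4^7\leq0.000115 .
\]
The sequence $(n+\frac14)c_n^2$ is increasing and converges to $1/\pi$, so $c_n^7\leq0.0182\,(n+\frac14)^{-7/2}$. Moreover, convexity gives $\sum_{n\geq5}(n+\frac14)^{-r}\leq4.75^{1-r}/(r-1)$ for $r>1$. We use these bounds for $n\geq5$, together with $2n-1\leq2(n+\frac14)$ and $\binom{2n-1}2\leq2(n+\frac14)^2$. Listing the terms with $n\leq4$, the terms with $n\geq5$, and the additional term in that order, we find that
\begin{align*}
\int\psi_1(\hat D)&\leq0.00927+0.00015\leq0.0095,\\
\int\psi_2(\hat D)&\leq0.01321+0.00235+0.00005\leq0.016,\\
\int\psi_3(\hat D)&\leq0.00847+0.03341+0.00116\leq0.044 .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $J$ is oblique then so is $D_\beta$ for every $\beta>0$. The theorem follows from Lemma~\ref{lem:RW} and Theorem~\ref{thm:general}.
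\end{proof}

\end{document}
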